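# Khovanov–Rozansky homology stabilizes at the bridge number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equivariant $\mathfrak{gl}_b$ complex of a link with $b$ bridges carries a third grading and determines both the $\mathfrak{gl}_N$ homology, for every $N$, and the triply graded homology. For a knot, it follows that the reduced $\mathfrak{sl}_N$ homology is the reduced triply graded homology as soon as $N$ is at least the bridge number. This bound is attained for every bridge number. We also construct the triply graded homology from an arbitrary link diagram.

## 1. Introduction

### 1.1. Background

Khovanov and Rozansky attached to a link one bigraded homology for each $\mathfrak{sl}_N$ [KR1], and a triply graded homology categorifying the HOMFLYPT polynomial [KR2]. The former can be computed from any diagram. It has an equivariant version, due to Krasner [Kr] and Wu [Wu2], which the foam evaluation of Robert and Wagner [RW] makes entirely combinatorial.

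Robert and Wagner point out that the triply graded homology has no such description. Its definition requires a closed braid, and the requirement is essential. Abel [Ab] found a diagram of the unknot to which the same recipe assigns the homology of the trefoil. Borodzik and Malashchuk [BM] showed that any two knots have diagrams on which it gives the same answer.

The two kinds of homology are related by a limit. Confirming a prediction of Dunfield, Gukov and Rasmussen [DGR], Rasmussen [Ra2] constructed a spectral sequence from the reduced triply graded homology $\overline H(K)$ of a knot to its reduced $\mathfrak{sl}_N$ homology $\overline H_N(K)$, and proved that it degenerates for $N$ large. His threshold comes from the range of degrees in $\overline H(K)$. It is elementary that the braid index is also large enough (Remark 2.6). Yet two-bridge knots have unbounded braid index, and for all of them $N=2$ suffices [Ra1].

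The aim of this paper is to show that the two-bridge phenomenon is the first case of a general theorem, and to use that theorem to free the triply graded homology from braids.

### 1.2. Summary of the results

#### 1.2.1. Main result

We work over $\mathbb C$, with uncolored oriented links. To a commutative $\mathbb C$-algebra $S$ and a polynomial $P\in S[t]$ corresponds a complex $\mathcal K_P$, recalled in Section 2. Three choices matter most:

- $P=t^N$ gives the $\mathfrak{sl}_N$ homology.
- $P_N=t^N-E_1t^{N-1}+\dots+(-1)^NE_N$, over $S_N=\mathbb C[E_1,\dots,E_N]$, gives the equivariant complex $C_N$. In [RW], $E_j$ is the $j$-th elementary symmetric polynomial in the variables $X_1,\dots,X_N$.
- $P=0$ gives the unreduced triply graded homology $\mathrm{HHH}$.

Let $A_b=\mathbb C[x_1,\dots,x_b,c_0,\dots,c_{b-1}]$. It is bigraded by $\deg x_i=(2,0)$ and $\deg c_i=(-2i,1)$.

**Theorem A.** *Let $L$ be a link presented with $b$ bridges, and let $x_i$ act by a dot on the $i$-th bridge. There is a bounded complex $\mathbf U$ of finitely generated free bigraded $A_b$-modules such that, for every $S$ and $P$,*
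$$\mathcal K_P\simeq \mathbf U\otimes_{A_b}S[x_1,\dots,x_b],\qquad\text{where}\quad \sum_i c_it^i\longmapsto P \bmod \prod_{i=1}^b(t-x_i).$$
*In particular $\mathbf U\simeq C_b$, and $C_N\simeq \mathbf U\otimes\mathbb C[E_1,\dots,E_{N-b}]$ for every $N\ge b$.*

Theorem 3.5 specifies the gradings. The proof starts from an observation about the formula of [RW]: a braid-like foam on $b$ strands uses at most $b$ of the $N$ pigments at a time. This suggests that $N-b$ equivariant parameters split off from the category of webs with $2b$ ends. We prove such a splitting for matrix factorizations, so that the complex of a tangle becomes a family over these parameters. The complex of a trivial tangle is rigid, and hence its family is constant.

The deformation argument is a standard one for tilting complexes, see Rickard [Ri]. The reduction of partially closed braids follows Wu [Wu1], Rasmussen [Ra2] and Jaeger [Ja].

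#### 1.2.2. Bridge number and arbitrary diagrams

Write $b(K)$ for the bridge number of a knot $K$.

**Theorem B.** *For every knot $K$ and every $N\ge b(K)$, Rasmussen's spectral sequence degenerates. With the gradings of [Ra2],*
$$\overline H_N^{I,J}(K)\cong\bigoplus_{i+Nj=I,\ (k-j)/2=J}\overline H^{i,j,k}(K).$$
*For each $p\geq2$ there are knots of bridge number $p$ for which this fails at $N=p-1$.*

Thus the $\mathfrak{sl}_3$ homology of a three-bridge knot is already its triply graded homology, regraded. Conversely, a non-zero differential at rank $N$ forces $b(K)>N$. This lower bound is of a different nature from the torsion bound of Juhász, Miller and Zemke [JMZ].

In the next statement, $K(\cdots)$ denotes a Koszul complex. The complex $C_P(D)$ is the cube of resolutions of a diagram $D$, after taking the homology of each matrix factorization.

**Theorem C.** *Let $D$ be any diagram of a link $L$.*

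1. *Suppose that $D$ has $N$ local maxima, with dots $x_1,\dots,x_N$ on them. Then*
$$\mathrm{HHH}(L)\cong H\Big(C_N(D)\otimes K\big(E_1-e_1(x),\dots,E_N-e_N(x)\big)\Big),$$
*where the gradings on the left are specialized as for $\mathfrak{sl}_N$.*
2. *Let $a=a_0+a_1t+\dots+a_{m-1}t^{m-1}$ have indeterminate coefficients. For all large $m$ there is an isomorphism of triply graded spaces*
$$\mathrm{HHH}(L)\cong H\big(C_a(D)\otimes K(a_0,\dots,a_{m-1})\big).$$

*Both statements hold up to an overall shift.*

In the language of foams, the first formula says: take one pigment for each maximum, and identify the alphabet of pigments with the alphabet of dots. The second says how to repair the construction of [KR2] on a general diagram: take homology with a generic potential first, and only then set the potential to zero, in the derived sense.

All proofs use the matrix factorization model. The comparison with foams serves only for interpretation.

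### 1.3. Outline of the paper

Section 2 recalls the complexes attached to a potential. Section 3 treats trivial tangles and proves Theorem A. Section 4 proves Theorems B and C and lists some questions. Three algebraic lemmas are proved in Appendix A.

## 2. Link complexes with an arbitrary potential

### 2.1. Potentials and remainders

**Notation 2.1.** For sequences $z,w$ in a commutative ring, $\{z;w\}$ is the exterior algebra on variables $\theta_i$, with the odd operator $\sum z_i\theta_i^*+\sum w_i\theta_i$. It is a matrix factorization of $\sum z_iw_i$.

The Koszul complex $K(z)$ is the tensor product of the cones of the $z_i$. For a polynomial $r(t)$ with a specified bound on its degree, $K(r)$ is the Koszul complex on its coefficients. We abbreviate $M\otimes\mathbb C[g]$ to $M[g]$.

The variable $t$ and all edge variables have bidegree $(2,0)$. A polynomial $P$ with indeterminate coefficients is given bidegree $(0,1)$. The *$N$-degree* of the bidegree $(i,j)$ is $i+2Nj$. This is the quantum degree of the $\mathfrak{gl}_N$ theory, in which $E_j$ has degree $2j$. Overall shifts are suppressed.

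Let $x,y$ be alphabets of size $k$. Put $f_x=\prod(t-x_i)$ and $f_y=\prod(t-y_i)$, and define $u_j$ by
$$f_y-f_x=\sum_{j=1}^k u_jt^{k-j}.$$
For $f$ monic of degree $k$, let $v_j(P,f)$ be the coefficient of $t^{-1}$ in the expansion of $t^{k-j}P/f$ at infinity. Finally set
$$f_s=(1-s)f_y+sf_x,\qquad V_j(P)=\int_0^1v_j(P,f_s)\,ds .$$
These expressions are linear in $P$. They therefore make sense when the coefficients of $P$ involve $x$ and $y$.

**Lemma 2.2.**

1. *If $W'=P$, then $\sum_j u_jV_j(P)=\sum_iW(x_i)-\sum_iW(y_i)$.*
2. *We have $V_j(P)\equiv v_j(P,f_x)$ modulo the ideal $(u)$.*
3. *The $v_j(P,f)$ are obtained from the coefficients of $P\bmod f$ by a unitriangular matrix, whose entries are polynomials in the coefficients of $f$.*
4. *If $f_x^m$ divides $P$, then $V_j(P)\in(u)^m$.*

*Proof.* For generic values, the roots $z_i$ of $f_s$ satisfy $f_s'(z_i)\,dz_i/ds=\sum_ju_jz_i^{k-j}$. The residue formula gives
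$$\frac{d}{ds}\sum_i W(z_i)=\sum_j u_jv_j(P,f_s),$$
and (1) follows by integration. Statements (2) and (3) follow from the definitions. For (4), note that $f_x\equiv-(1-s)\sum u_jt^{k-j}$ modulo $f_s$. ∎

### 2.2. The cube of resolutions

The vertices of a tangle diagram $D$ are its crossings and some bivalent marks, with at least one mark on each strand. Every edge carries a variable. At a vertex, $x$ denotes the outgoing alphabet and $y$ the incoming one.

A mark is given the factorization $\{u_1;V_1\}$. At a crossing, put $\lambda=x_1-y_1$ and $\mu=x_1-y_2$, so that $\lambda\mu=x_1u_1+u_2$. The oriented resolution and the wide edge are given, respectively, the factorizations
$$\{u_1;V_1-x_1V_2\}\otimes\{\lambda;\mu V_2\},\qquad \{u_1;V_1-x_1V_2\}\otimes\{\lambda\mu;V_2\}.\tag{2.1}$$

There are maps in both directions, acting on the second factor. From left to right the map is $(1,\theta)\mapsto(\mu,\theta)$, and from right to left it is $(1,\theta)\mapsto(1,\mu\theta)$. A crossing is given the two-term complex formed by one of these maps, according to its sign.

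The tensor product over all vertices is a complex of factorizations $[D]_P$. If $D$ is closed, the total potential is zero, and we obtain $C_P(D)$ by taking the homology of each factorization. We write $[D]_N$ and $C_N(D)$ when $P=P_N$. This is the construction of [KR1, Kr, Wu2], written in the bases used in [KR2, Ra2].

Both composites of the maps above are multiplication by $\mu$. Hence two edge variables on the same component of a link act homotopically on $C_P(D)$, through a homotopy that is linear over $S$ and over all edge variables. We call this *dot sliding*.

We use the following known results.

**Theorem 2.3** ([KR1, Kr, Wu2, Wu3]). *Consider graded factorizations over the ring generated by $S_N$ and the boundary variables.*

1. *The terms of $[D]_N$ are homotopy equivalent to factorizations of finite rank. Over any positively graded polynomial ring, the homotopy category of such factorizations is Krull–Schmidt.*
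2. *As a complex over this homotopy category, $[D]_N$ is invariant up to homotopy equivalence and shifts under changes of marks and all oriented Reidemeister moves. Gluing an arc to an end is naturally isomorphic to renaming its variable.*
3. *Let $B_i$ be the wide edge on strands $i,i+1$. Distant $B_i$ commute, and*
$$B_iB_i\simeq[2]B_i,\qquad B_iB_{i+1}B_i\oplus B_{i+1}\simeq B_{i+1}B_iB_{i+1}\oplus B_i .$$
*Up to parity, a circle is $[N]$ copies of the empty web, and a wide edge with one strand closed is $[N-1]$ copies of an arc.*
4. *For $D$ closed, the terms of $C_N(D)$ are free of finite rank over $S_N$, and $P_N(x)$ acts by zero for every edge variable $x$.*

### 2.3. Closed braids

Let $\beta$ be a braid word on $n$ strands. Put $R=\mathbb C[x_1,\dots,x_n]$ and $F=\prod_{i\le n}(t-x_i)$.

The factorization of a resolution of $\beta$ has the form $\{z;w\}$. The sequence $z$ is regular and independent of $P$, and the quotient of the ring of edge variables by $(z)$ is a Bott–Samelson bimodule. The maps of the cube induce the Rouquier complex $T_\beta$ on these quotients.

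Let $B$ be a Soergel bimodule, with $x$ acting on the left and $y$ on the right. Its Hochschild homology $\mathrm{HH}(B)$ is the homology of $B\otimes\Lambda(\theta_1,\dots,\theta_n)$ for $\partial=\sum(x_i-y_i)\theta_i^*$. Choose homogeneous polynomials $u_{ji}$ with $u_j=\sum_iu_{ji}(x_i-y_i)$, and put
$$\xi_j=-\sum_iu_{ji}\theta_i,\qquad d_P=\sum_{j=1}^nv_j(P,F)\,\xi_j .$$
Since $u_j$ vanishes on $B$, the operator $\xi_j$ anticommutes with $\partial$. So $d_P$ is a differential on $\mathrm{HH}(B)\otimes S$, natural in $B$.

**Definition 2.4.** The complex $\mathcal K_P=\mathcal K_P(\beta)$ is the total complex of $\mathrm{HH}(T_\beta)\otimes S$ for $d_P$ and the differential of $T_\beta$. Each $\theta_i$ has bidegree $(0,-1)$ and homological degree $1$.

This is a complex of $R\otimes S$-modules. Dot sliding holds on it, with $R\otimes S$-linear homotopies, because the homotopies on $T_\beta$ are bimodule maps. By Khovanov's theorem [Kh], $H(\mathcal K_0)$ is the triply graded homology of the closure $\widehat\beta$.

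**Proposition 2.5.** *If $P$ is monic of positive degree, there is an $R\otimes S$-linear quasi-isomorphism $\mathcal K_P\to C_P(\widehat\beta)$.*

*Proof.* Rasmussen proved that for $P=t^N$ and $B$ a Bott–Samelson bimodule, the homology of $(\mathrm{HH}(B),d_P)$ lies in the top Hochschild degree $n$ [Ra2, §5]. By the graded Nakayama lemma the same holds for $P_N$, and the top homology is then free over $S_N$. The complex for $P_N$ therefore splits over $S_N$, and the statement follows for every monic $P$ by base change.

By Lemma A.1, the factorization of the $n$ closing arcs is isomorphic to $\{x_i-y_i;\,-\sum_jV_ju_{ji}\}$. Tensor it with the projection $\{z;w\}\to B\otimes S$. The result is a quasi-isomorphism: filter by exterior degree in $\{z;w\}$ and use the regularity of $z$. By Lemma 2.2(2), its target is $B\otimes\Lambda\otimes S$ with differential $\partial+d_P$.

Now filter by exterior degree in $\Lambda$. By the first paragraph, the homology of the target is $(\mathrm{HH}_n(B)\otimes S)/\operatorname{im}d_P$, naturally in $B$. The projection of $\mathcal K_P$ onto these cokernels is the required map. ∎

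**Remark 2.6.** By Lemma 2.2(3), $\mathcal K_P$ depends only on $P\bmod F$. This is the elementary analogue of Theorem A, with the number of strands in place of the number of bridges. It rests on the fact that $F$ is the same at every level of a braid-like web. That fact fails for the resolutions of a plat.

## 3. Rigidity of trivial tangles

### 3.1. Splitting off equivariant parameters

Fix integers $b<n$. Throughout this section the rank of the equivariant theory is $N=n$.

Let $Q=\mathbb C[x_1,\dots,x_b,y_1,\dots,y_b]$. Let $u_j$ and $V_j=V_j(P_n)$ refer to these two alphabets of size $b$, and put $g=(E_1,\dots,E_{n-b})$.

The polynomial $V_j$ is homogeneous, and it becomes $\pm E_{n-j+1}$ when $x=y=0$. Therefore
$$Q\otimes S_n=Q[V_1,\dots,V_b][g]\tag{3.1}$$
is a polynomial ring in the displayed variables. A tangle with outputs $x$ and inputs $y$ has potential $\sum u_jV_j$. In these coordinates, the potential does not involve $g$.

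**Definition 3.1.** A graded factorization of $\pm\sum u_jV_j$ is *extended* if it is homotopy equivalent to $M[g]$, for a graded factorization $M$ of finite rank over $Q[V]$.

Write $\mathrm{HOM}$ for homotopy classes of even morphisms of all quantum degrees. For $M,M'$ of finite rank, $\mathrm{HOM}(M,M')$ is bounded below in quantum degree, and
$$\mathrm{HOM}(M[g],M'[g])=\mathrm{HOM}(M,M')[g].\tag{3.2}$$
So the degree zero endomorphism ring of $M[g]$ maps onto that of $M$ with nilpotent kernel. Extension therefore preserves indecomposability. By the Krull–Schmidt property, a direct summand of an extended factorization is extended.

**Proposition 3.2.** *Let $T$ be obtained from a braid by closing all strands but the first $b$. Every term of $[T]_n$ is extended. So is the factorization of the $b$ arcs that close $T$.*

*Proof.* First consider a word in $B_1,\dots,B_{b-1}$. Its factorization is $\{z;w\}$ with $z$ regular. Each $u_j$ lies in the ideal $(z)$ of the ring of edge variables, say $u_j=\sum_i r_{ji}z_i$. Lemma A.1 gives
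$$\{z;w\}\cong\Big\{z_i;\ \sum_jV_jr_{ji}\Big\}.$$
The right side has the form $M[g]$. Setting $g=0$ shows that $M$ is homotopy equivalent to a factorization of finite rank. So the word is extended. The same argument applies to the closing arcs.

Next consider a partially closed word on $m>b$ strands. The relations in Theorem 2.3(3) between the $B_i$ present the Hecke algebra $\mathcal H_m$ over $\mathbb Z[q^{\pm1}]$, and
$$\mathcal H_m=\mathcal H_{m-1}+\mathcal H_{m-1}B_{m-1}\mathcal H_{m-1}.$$
Closing the last strand of a word of either type on the right gives shifted copies of a word on $m-1$ strands.

By induction, the class of our web in the split Grothendieck group is an integral combination of shifts of words on $b$ strands. By the Krull–Schmidt property, each of its indecomposable summands is a summand of such a shifted word. Hence it is extended. ∎

### 3.2. The complex of a trivial tangle

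Call a tangle *trivial* if it is isotopic, relative to its ends, to $b$ crossingless cups followed by a braid on $2b$ strands. The strands of this braid have mixed orientations.

**Lemma 3.3.** *If $T$ is trivial and $X=[T]_n$, then the complex $\mathrm{HOM}^\bullet(X,X)$ has no cohomology outside degree zero.*

*Proof.* Tensoring with the complex of the braid is a functor between homotopy categories of complexes of factorizations. By Theorem 2.3(2) it is an equivalence, with inverse given by the inverse braid. It commutes with shifts, and $X$ is the image of the complex of the cups. The latter is concentrated in one homological degree. ∎

This lemma uses the second Reidemeister move with antiparallel strands, the move that fails for $P=0$. It is the reason for passing through the equivariant theory.

**Proposition 3.4.** *Suppose that the tangle $T$ of Proposition 3.2 is trivial. Then $[T]_n\cong X_0[g]$ for a bounded complex $X_0$ over the homotopy category of finite rank factorizations over $Q[V]$.*

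*Proof.* Write the terms of $X=[T]_n$ as $M^i[g]$. By (3.2), the differential $d$ is a polynomial in $g$. Let $d_0$ be its constant term, and put $X_0=(M^\bullet,d_0)$.

The complex $\mathrm{HOM}^\bullet(X_0,X_0)$ is the quotient of $\mathrm{HOM}^\bullet(X,X)$ by the sequence $g$, which is regular on each term. The long exact sequence shows that dividing by a regular element preserves the vanishing of cohomology in all positive degrees. Lemma 3.3 therefore gives
$$H^1\big(\mathrm{HOM}^\bullet(X_0,X_0)\big)=0.$$

Suppose that $d\equiv d_0+\delta$ modulo $(g)^{k+1}$, where $\delta$ has order exactly $k\ge1$ in $g$. The equation $d^2=0$ gives $d_0\delta+\delta d_0=0$. Hence $\delta=d_0h-hd_0$, for some $h$ of order $k$ in $g$ and of homological and quantum degree zero. Then
$$(1+h)\,d\,(1+h)^{-1}\equiv d_0 \pmod{(g)^{k+1}}.$$

The variables $g$ have positive degree and the spaces $\mathrm{HOM}(M^i,M^j)$ are bounded below. So every map of quantum degree zero and sufficiently high order in $g$ vanishes. Thus $1+h$ is invertible, and the process reaches $d_0$ in finitely many steps. ∎

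### 3.3. The universal complex and the main theorem

Let $L$ be presented with $b$ bridges. Draw it as a plat whose upper caps are nested and coherently oriented. Removing these caps leaves a trivial tangle $T$ with $b$ inputs and $b$ outputs, whose closure is $L$.

Apply Alexander's braiding procedure to $T$, leaving the closing arcs untouched (see [Ja] for the case $b=2$). This presents $T$ as the partial closure of a braid $\beta$ on $n$ strands, and after a stabilization we may assume $n>b$. Then $L=\widehat\beta$, and $x_1,\dots,x_b$ are the dots on the bridges. Put
$$f=\prod_{i\le b}(t-x_i),\qquad c=\sum_{i<b}c_it^i,\qquad A=A_b.$$

**Theorem 3.5.** *There is a bounded complex $\mathbf U$ of finitely generated free bigraded $A$-modules with the following property. For every $S$ and $P\in S[t]$,*
$$\mathcal K_P(\beta)\simeq\mathbf U\otimes_AS[x_1,\dots,x_b],\qquad c\mapsto P\bmod f,$$
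*in the derived category of $S[x_1,\dots,x_b]$-modules. The isomorphism preserves the bidegree if $P$ is homogeneous of bidegree $(0,1)$, in particular if $P=0$. It preserves the $N$-degree if $P$ is homogeneous of $N$-degree $2N$.*

*Proof.* Let $a=\sum_{i<n}a_it^i$ have indeterminate coefficients. Divide it by $f$:
$$a=\gamma f+c,\qquad \deg_t\gamma<n-b.$$
This identifies $\mathbb C[x_1,\dots,x_b][a]$ with the polynomial ring $A[\gamma]$. It makes $\mathcal K_a$ a complex of bigraded $A[\gamma]$-modules.

The tangle $T$ has no closed components. So for each $i>b$ we may choose $\kappa(i)\le b$ such that $x_i$ and $x_{\kappa(i)}$ lie on the same component of $L$. Put
$$\widetilde F=f\cdot\prod_{i>b}(t-x_{\kappa(i)}).$$
By dot sliding, the coefficients of $F/f-\widetilde F/f$ and of $F-\widetilde F$ act null-homotopically on $\mathcal K_a$.

**Claim 1.** *Identify $R[a]$ with $R\otimes S_n$ by $P_n=F+a$. Then $\mathcal K_a\simeq U'[g]$ in the derived category of $A[g]$-modules, for a bounded complex $U'$ of finitely generated $A$-modules.*

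We have $P_n\equiv a$ modulo $F$, so $\mathcal K_a=\mathcal K_{P_n}$. By Proposition 2.5 this is quasi-isomorphic to $C_n(\widehat\beta)$.

The complex $C_n(\widehat\beta)$ is obtained by tensoring $[T]_n$ with the closing arcs and taking homology term by term. By Propositions 3.2 and 3.4 it has the form $U'[g]$. Here $U'$ is a complex of finitely generated modules over $Q[V]/(x-y)$, because $x_i-y_i$ is null-homotopic on the closing arcs.

By Lemma 2.2, this ring is generated by $x_1,\dots,x_b$ and the coefficients of $P_n\bmod f$. Since $f$ divides $F$, that remainder is $c$. So the ring is $A$, which proves the claim.

**Claim 2.** *There is a bigraded $A[\gamma]$-linear quasi-isomorphism $\mathbf U[\gamma]\to\mathcal K_a$, with $\mathbf U$ a bounded complex of finitely generated free $A$-modules.*

The quotient of $P_n$ by $f$ is $G=F/f+\gamma$. Its non-leading coefficients are obtained from $g$ by a triangular change of variables over $\mathbb C[x_1,\dots,x_b]$. Hence the coefficients of
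$$\gamma'=G-\widetilde F/f$$
are free polynomial generators of $A[g]$ over $A$.

By Claim 1, the inclusion $\mathcal K_a\to\mathcal K_a\otimes K(\gamma')$ is isomorphic, in the derived category of $A$-modules, to the evaluation map $U'[\gamma']\to U'$. So it has a section, and its target has finitely generated homology.

The coefficients of $\gamma-\gamma'$ act null-homotopically. By Lemma A.2, both conclusions also hold for $\mathcal K_a\to\mathcal K_a\otimes K(\gamma)$. Lemma A.3 now gives the claim.

We finish the proof. The coefficients of $a-(P\bmod F)$ form a regular sequence on each term of $\mathcal K_a\otimes S$. The quotient is $\mathcal K_P$, by Remark 2.6. Using Lemma A.2 and then Claim 2, we get
$$\begin{aligned}\mathcal K_P&\simeq\mathcal K_a\otimes S\otimes K\big(a-(P\bmod F)\big)\\&\cong\mathcal K_a\otimes S\otimes K\big(a-(P\bmod\widetilde F)\big)\\&\simeq\mathbf U[\gamma]\otimes S\otimes K\big(a-(P\bmod\widetilde F)\big).\end{aligned}$$

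The last Koszul complex resolves the quotient $A[\gamma]\otimes S\to S[x_1,\dots,x_b]$ given by $a\mapsto P\bmod\widetilde F$. Since $f$ divides $\widetilde F$, this quotient sends $c$ to $P\bmod f$. Each of the three steps is homogeneous under the stated hypotheses on $P$. ∎

For $P=P_N$ with $N\ge b$, division by $f$ identifies $S_N[x_1,\dots,x_b]$ with $A[E_1,\dots,E_{N-b}]$. This gives the last sentence of Theorem A.

## 4. Applications and questions

### 4.1. Reduced homology of knots

*Proof of the first part of Theorem B.* Let $K=\widehat\beta$ be as in Section 3.3, with $b=b(K)$. Its reduced $\mathfrak{sl}_N$ complex is $C_{t^N}(\widehat\beta)/(x_1)$.

By Theorem 2.3(4), the terms of $C_N(\widehat\beta)$ are modules over
$$S_N[x_1]/(P_N(x_1))=\mathbb C[x_1,E_1,\dots,E_{N-1}].$$
They are free of finite rank over $S_N$. So they are maximal Cohen–Macaulay, hence free, over this polynomial ring. Moreover, $E_N$ acts as a multiple of $x_1$. Consequently
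$$\dim H\big(\mathcal K_{t^N}\otimes K(x_1)\big)=\dim H\big(C_N(\widehat\beta)\otimes K(x_1,E_1,\dots,E_N)\big)=2\dim\overline H_N(K).$$

Similarly, $\mathcal K_0$ is the reduced triply graded complex tensored with the Hochschild homology of $\mathbb C[x_1+\dots+x_n]$. Hence
$$\dim H\big(\mathcal K_0\otimes K(x_1)\big)=2\dim\overline H(K).$$

Since $K$ is a knot, $x_i-x_1$ is null-homotopic on $\mathcal K_a\otimes K(\gamma)$. It is therefore null-homotopic on the free resolution $\mathbf U$ of this complex. Thus every $x_i$ is null-homotopic on $\mathbf U\otimes K(x_1)$.

If $N\ge b$, the coefficients of $t^N\bmod f$ lie in the ideal $(x_1,\dots,x_b)$. Theorem 3.5 and Lemma A.2 give
$$\begin{aligned}\mathcal K_{t^N}\otimes K(x_1)&\simeq\mathbf U\otimes K(x_1)\otimes K\big(c-(t^N\bmod f)\big)\\&\cong\mathbf U\otimes K(x_1)\otimes K(c)\simeq\mathcal K_0\otimes K(x_1).\end{aligned}$$
So $\overline H_N(K)$ and $\overline H(K)$ have the same finite dimension. The spectral sequence of [Ra2, Theorem 2] must degenerate, and the graded isomorphism follows. ∎

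The second part of Theorem B is a consequence of the next result.

**Proposition 4.1.** *Suppose that a knot $K$ is the closure of $\Delta^2\beta'$, where $\Delta^2$ is the full twist on $p\ge2$ strands and $\beta'$ is a positive word. There is a homological degree in which $\overline H_N(K)$ is non-zero exactly when $N\ge p$. In particular $b(K)=p$.*

*Proof.* After taking a mirror image if necessary, the Rouquier complex of a generator is $B_i\to R(1)$, in degrees $0$ and $1$. Here $(1)$ lowers quantum degrees by one.

Let $w_0$ be the longest permutation, and let $B_z$ be the indecomposable Soergel bimodule of a permutation $z$. By [EW, Theorem 6.9], the minimal Rouquier complex of $\Delta$ starts with $B_{w_0}$ in degree $0$. Its term in degree $1$ is a sum of bimodules $B_z(1)$ with $z<w_0$.

Tensor two copies of this complex with $T_{\beta'}$. Recall that $B_zB_{w_0}$ and $B_{w_0}B_z$ are sums of bimodules $B_{w_0}(k)$ with $|k|\le\ell(z)$, and that both extreme values occur. Put $m=\ell(w_0)+\ell(\beta')$. The resulting complex starts in degree $0$, and:

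- its term of degree $0$ is a sum of shifts of $B_{w_0}$, including $B_{w_0}(-m)$;
- its term of degree $1$ is a sum of bimodules $B_{w_0}(k)$ with $k\ge2-m$.

By Proposition 2.5, the $\mathfrak{sl}_N$ complex is obtained by applying the functor $\mathcal F_N(B)=\mathrm{HH}_p(B)/\operatorname{im}d_{t^N}$.

Up to shift, $B_{w_0}=\mathbb C[x,y]/(u)$. So $\mathrm{HH}(B_{w_0})$ is the exterior algebra over $R$ on the $\xi_j$. It follows that $\mathcal F_N(B_{w_0})$ is the quotient of $R$ by the coefficients of $t^N\bmod F$. This space is finite dimensional, and it is non-zero exactly when $N\ge p$.

For $N<p$ there is therefore no homology in degree $0$. For $N\ge p$, a vector of top quantum degree in $\mathcal F_N(B_{w_0})(-m)$ is a non-zero cycle, for degree reasons.

To pass to reduced homology, note that the complex $C_{t^N}$ of the braid closure is free over $\mathbb C[x]/(x^N)$ and starts in degree $0$. Its socle is isomorphic to the reduced complex. So the reduced homology in degree $0$ is the socle of the unreduced one, and the two vanish together.

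The first part of Theorem B now excludes $b(K)<p$. Clearly $b(K)\le p$. ∎

The equality $b(K)=p$ is not new. It is due to Schubert [Sch] for torus knots, to Krishna and Morton [KM] for L-space knots of this form, and to Himeno [Hi] in general. The last two papers use knot Floer homology.

### 4.2. Arbitrary diagrams

*Proof of Theorem C(1).* Consider any diagram $D$ of $L$ with $N$ dots, and put $f=\prod_{i\le N}(t-x_i)$. By Lemma A.2, sliding a dot does not change the homology of $C_N(D)\otimes K(P_N-f)$. By Theorem 2.3(2), neither does a Reidemeister move away from the dots. So this homology depends only on $L$ and on the number of dots on each component.

Suppose that $L$ has a bridge presentation with these numbers of bridges on its components. This holds when the dots are the maxima of $D$, since the maxima can be pulled above the minima. Apply Theorem 3.5 with $b=N$. For the potential $P_N$ we have $c=P_N-f$, and so
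$$C_N(\widehat\beta)\otimes K(P_N-f)\simeq\mathbf U\otimes K(c)\simeq\mathcal K_0.$$
These isomorphisms preserve the homological degree and the $N$-degree. ∎

Bridges can be added to any component. The formula therefore also holds whenever every component carries sufficiently many dots. We use this to recover the third grading.

Let $D$ be a closed diagram, and let $Z$ be the polynomial ring in its edge variables $x_e$. By linearity of the $V_j$, the cube is defined for polynomials $P$ with coefficients in any $Z$-algebra.

**Lemma 4.2.** *There is a power $f_0$ of $\prod_e(t-x_e)$ such that $C_P(D)\cong C_{P+hf_0}(D)$ for all $P$ and $h$. The isomorphism is linear over the coefficient ring. It is homogeneous if $P$ and $hf_0$ are homogeneous of the same degree.*

*Proof.* Let $p$ range over the pairs formed by a vertex and an index $j$ at that vertex. Every factorization in the cube has differential $\partial+\sum_pV_p(P)\xi_p$, with $\partial$ and $\xi_p$ independent of $P$. At a crossing, (2.1) gives
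$$\xi_1=\theta_1,\qquad \xi_2=-x_1\theta_1+\mu\theta_2\quad\text{or}\quad \xi_2=-x_1\theta_1+\theta_2,$$
according to the resolution. The $\xi_p$ anticommute, they satisfy $[\partial,\xi_p]=u_p$, and they commute with the maps of the cube.

By Lemma A.1, it suffices to choose $f_0$ so that each vector $V(t^if_0)$ is a Koszul boundary for the sequence $(u_p)$. This vector is a Koszul cycle, because $D$ is closed.

Let $I\subset Z$ be the ideal generated by the $u_p$. If $f_0=\prod_e(t-x_e)^r$, the entries of $V(t^if_0)$ lie in $I^r$, by Lemma 2.2(4). By the Artin–Rees lemma, for $r$ large every cycle with entries in $I^r$ lies in $I$ times the module of cycles. Such a cycle is a boundary, since $I$ annihilates Koszul homology. ∎

*Proof of Theorem C(2).* For generic $a$, grade the exterior variables so that the differential of each factorization has bidegree $(1,\tfrac12)$. Then $C_a(D)$ is a complex of bigraded modules, and
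$$H_m=H\big(C_a(D)\otimes K(a)\big)$$
is triply graded.

Let $m_0=\deg_tf_0$. For $m\ge m_0$, write $a=\gamma f_0+a'$ with $\deg_ta'<m_0$. This is an invertible $Z$-linear change of variables, so $K(a)\cong K(a')\otimes K(\gamma)$. Lemma 4.2 gives $C_a(D)\cong C_{a'}(D)[\gamma]$. Hence $H_m\cong H_{m_0}$ as triply graded spaces.

Now take $m=N=km_0$, and identify $Z[a]$ with $Z\otimes S_N$ by $P_N=f_0^k+a$. Lemma 4.2 gives
$$C_a(D)\otimes K(a)\cong C_N(D)\otimes K(P_N-f_0^k).$$
For large $k$, the right side computes $\mathrm{HHH}(L)$, by the extension of part (1) noted above. Thus $H_{m_0}$ and $\mathrm{HHH}(L)$ agree in homological degree and $N$-degree, up to a shift, for arbitrarily large $N$.

Both spaces are finitely generated over polynomial rings whose variables have bidegree $(2,0)$. Their Poincaré series therefore become finite sums of monomials after multiplication by a common power of $1-q^2$. For $N$ large, passing to the $N$-degree is injective on the finitely many differences of exponents that occur. So the two series agree up to a monomial. ∎

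### 4.3. Further possible developments

- **Colors.** For a knot colored by the $k$-th exterior power, the argument suggests stabilization at $N=k\,b(K)$. We have treated only $k=1$.
- **Integral coefficients.** The evaluation of [RW] is integral, and the lifting argument in Proposition 3.4 does not need a field. We expect Theorem A to hold over $\mathbb Z$.
- **Meridional rank.** Lobb and Zentner [LZ] relate webs to unitary representations in which meridians act, up to a scalar, by complex reflections. A group generated by $r$ meridians has no irreducible representation of this kind in dimension greater than $r$. Can the bridge number in Theorem B be replaced by the meridional rank?

## Appendix A. Three lemmas on Koszul complexes

**Lemma A.1.** *Let $\partial,\xi_1,\dots,\xi_m$ be odd operators on a module over a commutative $\mathbb C$-algebra. Suppose that the $\xi_p$ anticommute and square to zero, and that $[\partial,\xi_p]$ is a scalar $z_p$. If $w_p-w_p'=\sum_qM_{qp}z_q$ for an antisymmetric matrix $M$, then $\partial+\sum w_p\xi_p$ and $\partial+\sum w_p'\xi_p$ are conjugate by a polynomial in the $\xi_p$.*

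*In particular, $\{z;w\}\cong\{z;w'\}$ if $z$ is regular and $\sum z_pw_p=\sum z_pw_p'$.*

*Proof.* Put $\alpha=\sum_{q<p}M_{qp}\xi_q\xi_p$. Then $[\partial,\alpha]=\sum(w_p-w_p')\xi_p$, which commutes with $\alpha$. Conjugation by $e^\alpha$ gives the first statement. For the second, the matrix $M$ exists because the first Koszul homology of a regular sequence vanishes. ∎

**Lemma A.2.** *Let $\mathcal K$ be a complex of modules over a commutative ring. Suppose that each $z_i-z_i'$ is null-homotopic on $\mathcal K$, through a homotopy linear over this ring. Then there is an isomorphism $\mathcal K\otimes K(z)\cong\mathcal K\otimes K(z')$ that restricts to the identity on $\mathcal K$. It is homogeneous if the data are.*

*Proof.* The left side is the cone of $z_1$ on $\mathcal K\otimes K(z_2,z_3,\dots)$. On this complex $z_1$ and $z_1'$ are still homotopic. Homotopic maps have isomorphic cones, by an isomorphism that is the identity on the target. Replace the $z_i$ one at a time. ∎

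**Lemma A.3.** *Let $A=A_b$, and let $\gamma$ be a finite family of homogeneous variables of second degree $1$. Let $\mathcal K$ be a bounded complex of bigraded $A[\gamma]$-modules, bounded below in the second degree. Suppose that:*

- *the homology of $\mathcal K\otimes K(\gamma)$ is finitely generated over $A$;*
- *the inclusion $\iota:\mathcal K\to\mathcal K\otimes K(\gamma)$ has a section in the derived category of ungraded $A$-modules.*

*Then there is a bigraded $A[\gamma]$-linear quasi-isomorphism $\mathbf U[\gamma]\to\mathcal K$, where $\mathbf U$ is a bounded complex of finitely generated free bigraded $A$-modules.*

*Proof.* By Hilbert's syzygy theorem, there is a bigraded quasi-isomorphism $\varepsilon:\mathbf U\to\mathcal K\otimes K(\gamma)$ with $\mathbf U$ as stated. The section yields an $A$-linear chain map $s:\mathbf U\to\mathcal K$ such that $\iota s$ is homotopic to $\varepsilon$.

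Since $\mathbf U$ is finitely generated, $s$ and the homotopy are finite sums of homogeneous maps. Keeping their components of bidegree zero, we may assume that $s$ is bigraded.

Extend $s$ to an $A[\gamma]$-linear map $\mathbf U[\gamma]\to\mathcal K$, and let $\mathcal C$ be its cone. The composite
$$\mathbf U\xrightarrow{\ \sim\ }\mathbf U[\gamma]\otimes K(\gamma)\longrightarrow\mathcal K\otimes K(\gamma)$$
is $\iota s$. So $\mathcal C\otimes K(\gamma)$ is acyclic.

A variable of second degree $1$ cannot act bijectively on a non-zero module that is bounded below in this degree. Removing the factors of $K(\gamma)$ one at a time, we conclude that $\mathcal C$ is acyclic. ∎
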